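\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Df}{\mathbf{D}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

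\title{Two-sided level sets of the planar discrete GFF:\\ a phase transition of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the set of vertices where the two-dimensional discrete Gaussian free field has absolute value at most $a$. Macroscopic crossings appear in this set at a finite level $a_c$, and recent simulations point to a transition of Berezinskii--Kosterlitz--Thouless type. We prove that the transition is of \emph{infinite order}: as $a\uparrow a_c$, the correlation length and the mean cluster size diverge faster than every power of $1/(a_c-a)$. This follows from an estimate which holds locally uniformly in $a$: a crossing of a box of size $N$ has at most $N^{o(1)}$ pivotal vertices on average.

The proof is non-perturbative and uses no arm exponent. We first show that at most scales below the correlation length, a path of high vertices can only travel as far as a sign cluster of the field on the metric graph. We then use Dynkin's isomorphism to convert these sign clusters into random walks, which allows us to compare pivotality at different scales.
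\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the way in which two-sided level sets of the planar discrete Gaussian free field (GFF) start to percolate. After recalling the model and its history in Section~\ref{ss:model}, we state the main results in Section~\ref{ss:main}, and the geometric fact behind them in Section~\ref{ss:geom}. The proof is outlined in Section~\ref{ss:strategy}.

\subsection{Two-sided level sets}\label{ss:model}

Let $B_N=[-N,N]^2\cap\Zb^2$. Let $\varphi_N$ be the centered Gaussian field whose covariance is the Green's function of simple random walk killed when it leaves $B_N$. Given $a>0$, a vertex is \emph{open} if the field there has absolute value at most $a$, and \emph{closed} otherwise. Open paths move between nearest neighbors, while closed paths may also use diagonals. We set
\begin{align*}
\Ec_N(a)&=\{\text{an open path of $\varphi_N$ joins $B_{N/4}$ to $\partial B_{N/2}$}\},\\
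\Ec'_N(a)&=\{\text{an open path of $\varphi_N$ crosses $B_{N/2}$ from left to right}\},
\end{align*}
and
\[
a_c=\inf\Big\{a:\ \liminf_{N\to\infty}\Pb(\Ec_N(a))>0\Big\}.
\]
The events $\Ec'_N$ give the same threshold \cite[Section~6.2]{GNQ}, and a comparison with Bernoulli percolation shows that $a_c>0$.

The density of open vertices tends to $0$ for every $a$, so it is not obvious that $a_c$ is finite. Percolation at a finite level was conjectured by Aru, Garban and Sep\'ulveda \cite{AGS}, who proved that it fails for vector-valued fields. Gao, Nolin and Qian \cite{GNQ} obtained crossings at level $C\sqrt{\log\log N}$, and a finite threshold for the occupation field of every subcritical loop soup. The GFF is borderline for their method, because the relevant four-arm exponent equals $2$, and their first open question asks for a better understanding of this case. Fang and Xu \cite[Theorem~1.1]{FX} then proved that $\inf_N\Pb(\Ec'_{2N}(a))\to1$ as $a\to\infty$. In particular $a_c<\infty$.

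This leaves the question of what kind of transition occurs at $a_c$. On the basis of large simulations, Wei, Nolin, Qian and Deng \cite{WNQD} estimate $a_c\approx1.536$ and predict a Berezinskii--Kosterlitz--Thouless (BKT) transition, with a correlation length of order $\exp(b/\sqrt{a_c-a})$. They also suggest that pivotal vertices play the role of vortices. This would be very different from Bernoulli percolation. On the triangular lattice, a critical crossing has $N^{3/4+o(1)}$ pivotal vertices on average, and as a result the correlation length diverges with exponent $4/3$ \cite{Ke,SmW}. For the $XY$ model, the BKT phase was established in \cite{FS}, and the singularity predicted by Kosterlitz \cite{Ko} is the subject of the recent preprint \cite{OAI}. For two-sided level sets, we know of no earlier result that excludes an ordinary power law.

\subsection{Main results}\label{ss:main}

Let $\mathbf P_a$ be the local limit of the law of $\varphi_N$ conditioned on the origin being open. It is the law of the GFF on $\Zb^2$ pinned at the origin, plus an independent constant which is uniform in $[-a,a]$. Write $\tau_a(x)$ for the $\mathbf P_a$-probability that an open path joins $0$ to $x$. The \emph{correlation length} $\xi(a)$ and the \emph{mean cluster size} $\chi(a)$ are defined by
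\[
\frac1{\xi(a)}=\lim_{n\to\infty}-\frac1n\log\tau_a((n,0)),\qquad \chi(a)=\sum_{x\in\Zb^2}\tau_a(x).
\]
The limit exists, and both quantities are finite for $a<a_c$ (see Section~\ref{s:final}).

\begin{theorem}[Infinite order]\label{t:main}
For every $p>0$,
\[
\lim_{a\uparrow a_c}(a_c-a)^p\,\xi(a)=\infty\qquad\text{and}\qquad\lim_{a\uparrow a_c}(a_c-a)^p\,\chi(a)=\infty .
\]
\end{theorem}

In other words, the critical exponents $\nu$ and $\gamma$ are both infinite. We deduce this from an estimate in finite volume. For either crossing event, let $\Piv_N(a)$ be the number of vertices that lie on every open crossing, with $\Piv_N(a)=0$ when there is no crossing.

\begin{theorem}[Few pivotal vertices]\label{t:piv}
Let $0<a_-<a_+<\infty$ and $\eta>0$. There exists $C$ such that for all $N\ge8$ and $a\in[a_-,a_+]$,
\[
\Eb[\Piv_N(a)]\le CN^\eta\qquad\text{and}\qquad\frac{d}{da}\Pb(\Ec_N(a))\le CN^\eta .
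\]
The same bounds hold for $\Ec'_N(a)$.
\end{theorem}

Thus the critical window is wider than every negative power of $N$: the crossing probabilities at levels $a_c-N^{-\eta}$ and $a_c$ differ by $o(1)$.

\begin{remark}
For the one-sided sets $\{\varphi_N\le a\}$, a change of level is a Cameron--Martin shift of bounded norm in the bulk, so the corresponding derivative is bounded. No such argument can work here. A shift moves the interval $[-a,a]$ without widening it, and the derivative is in fact unbounded, since $\liminf_N\Pb(\Ec_{2^N}(a))$ jumps at $a_c$ (see Section~\ref{ss:classical}).
\end{remark}

\begin{remark}
We do not obtain the precise form of the singularity predicted in \cite{WNQD}. Our argument uses compactness and gives no explicit rate. The result of \cite{FX} is needed only to know that $a_c$ is finite in Theorem~\ref{t:main}.
\end{remark}

\subsection{Geometry of the blocking paths}\label{ss:geom}

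Extend the field to the metric graph, and call the components of the set where it does not vanish \emph{sign clusters}. A closed path can step from one sign cluster to another. Our third result says that, as long as open crossings exist, such steps rarely help it to go far.

We write $D(x,r)$ for the Euclidean disc and $A(x;r,R)=D(x,R)\setminus D(x,r)$, omitting $x$ when $x=0$. Let $L(a)\le\infty$ be the smallest power of two $L\ge8$ such that $\Pb(\Ec_L(a))<\eps_0$, where $\eps_0$ is the universal constant of Lemma~\ref{l:fs}.

\begin{definition}
Let $K\ge10$ and $\delta>0$. A scale $r$ is \emph{$(K,\delta)$-defective} for $a$ if, for the GFF in $D(8Kr)$, the following event has probability greater than $\delta$: a closed path crosses $A(4r,2Kr)$, but no sign cluster crosses $A(5r,Kr)$.
\end{definition}

\begin{theorem}[Confinement]\label{t:conf}
Let $0<a_-<a_+<\infty$, $K\ge10$ and $\delta,\eta>0$. There exists $n_0$ such that if $a\in[a_-,a_+]$, $n\ge n_0$ and $2^{n+1}<L(a)$, then at most $\eta n$ of the scales $2,4,\dots,2^n$ are $(K,\delta)$-defective for $a$.
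\end{theorem}

\subsection{Strategy of the proof}\label{ss:strategy}

As in \cite{GNQ}, we view $\varphi_N^2/2$ as the occupation field of a loop soup.

\subsubsection*{From confinement to pivotal vertices}
We measure pivotality at scale $r$ by the probability that adding the local times of a random walk of size $r$ destroys the crossing, summed over the boxes of size $r$ where the walk may start. This quantity is bounded when $r$ is of order $N$, and it controls $\Eb[\Piv_N]$ when $r$ is of order $1$. A priori, it can grow by a factor $K^2$ between the scales $Kr$ and $r$. However, a pivotal box is the origin of a long closed path, hence usually of a sign cluster of size at least $Kr$. Dynkin's isomorphism replaces this cluster by an additional random walk, in the spirit of Werner's switching identity \cite{We}. Concatenating the two walks shows that the loss is only a constant, independent of $K$. The exceptional scales are absorbed by a system of weights.

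\subsubsection*{Proof of confinement}
Suppose that defective scales have positive density. They can be used to build small closed circuits which no sign cluster follows, and these circuits appear densely along the level lines of the continuum GFF. Open paths therefore cannot run along level lines. Now consider a scaling limit of the open cluster of the boundary. It lies in a first passage set of some level $u$. If $u$ were nearly optimal, the cluster would have to run along the level lines that bound this set. So $u$ can be lowered repeatedly, down to the height gap $2\lambda$. At that point, the independence of the signs gives a contradiction.

The insertion of circuits is an enhancement argument in the tradition of \cite{AG}, and the improvement of an optimal constant is reminiscent of \cite{GM}. The last step relies on the variance of a harmonic extension, which is also the starting point of \cite{AGS}.

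\subsection{Open questions}

\begin{enumerate}[(Q1)]
\item Is $\log\xi(a)=(a_c-a)^{-\sigma+o(1)}$ for some $\sigma>0$, and is $\sigma=1/2$? Any such lower bound would follow from a polylogarithmic version of Theorem~\ref{t:piv}.
\item For a loop soup of intensity smaller than $1/2$, the occupation field also has a percolation transition \cite{GNQ}. Both halves of our proof use the critical intensity. Is the correlation length exponent finite in that case?
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{s:setup} fixes notation and lists the isomorphism and convergence theorems that we use. Section~\ref{s:prelim} contains auxiliary estimates. Theorems~\ref{t:conf}, \ref{t:piv} and \ref{t:main} are proved in Sections~\ref{s:conf}, \ref{s:piv} and \ref{s:final}, respectively. Section~\ref{s:piv} needs only the statement of Theorem~\ref{t:conf}, and can be read before Section~\ref{s:conf}.

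\section{Setup and notations}\label{s:setup}

\subsection{Notations}
We fix $0<a_-<a_+<\infty$. All levels $a$ belong to $[a_-,a_+]$, and constants may depend on $a_\pm$. A planar set used as a domain stands for its lattice points, and we ignore roundings. If $V$ is a disc or a box, $sV$ is its concentric dilate. A circuit in an annulus is understood to surround the center. A \emph{continuum} is a compact connected set with more than one point.

A \emph{dyadic square} is a set $Q=x_Q+[0,r_Q)^2$, where $r_Q=2^k$ for some $k\ge0$ and $x_Q\in r_Q\Zb^2$. Its ancestors are the dyadic squares containing it, including itself.

\subsection{Loop soup and isomorphism theorems}
For a finite $V\subset\Zb^2$, let $\widetilde V$ be the union of $V$ and of the open edges with an endpoint in $V$. Take a loop soup of intensity $1/2$ on the metric graph of $\Zb^2$. Let $\Lc_V$ consist of its loops contained in $\widetilde V$, and let $X_V$ be their occupation field. Let $\varphi_V$ be the GFF on $\widetilde V$ with zero boundary values.

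By \cite{LJ,Lu16}, we can couple these objects so that $X_V=\varphi_V^2/2$, the clusters of loops are the sign clusters, and the signs are independent and uniform given $\Lc_V$. From now on, \emph{cluster} means sign cluster unless we say otherwise, and $z\leftrightarrow y$ means that $z$ and $y$ are in the same cluster. A vertex which is closed for $V$ remains closed for any larger domain.

Given the clusters that meet a fixed set, the other loops form a soup in the complement of these clusters. In particular, in an expected sum over the clusters $\Cc$ that contain a vertex, we may treat the loops outside $\Cc$ as a soup in $\widetilde V\setminus\Cc$. To see this, list each cluster under its first vertex.

Let $S$ be the simple random walk with jump rate $1$, with law $P_z$ when started at $z$. Let $\ell_s$ be its field of local times at time $s$, and $\zeta_V$ its exit time from $V$. Averaging Dynkin's isomorphism \cite{Dy,LJ} over the signs, we get for every function $G\ge0$ of the values at the vertices
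\begin{equation}\label{e:dynkin}
\Eb\big[|\varphi_V(z)\varphi_V(y)|\,\ind_{z\leftrightarrow y}\,G(X_V)\big]
=\Eb\otimes E_z\Big[\int_0^{\zeta_V}\ind_{S_s=y}\,G(X_V+\ell_s)\,ds\Big].
\end{equation}

We also use the isomorphism with boundary values \cite[Section~2]{ALS2}, which holds on any finite metric graph. For $t\ge0$, the field $(t+\varphi_V)^2/2$ is distributed as the sum of $X_V$ and of the occupation field of an independent Poisson process of boundary excursions, whose intensity is proportional to $t^2$. In this coupling the shifted field is positive on the excursions. In particular,
\begin{equation}\label{e:dom}
|t+\varphi_V|\ \text{ stochastically dominates }\ |\varphi_V| .
\end{equation}

\subsection{Scaling limits}\label{ss:limits}
Let $\Df$ be a Jordan domain with piecewise analytic boundary. Let $\varphi$ be the metric graph GFF in the dilate of $\Df$ by $N$, with space rescaled by $1/N$. We couple these fields so that they converge to a continuum GFF $\Phi$ in $\Df$. In our normalization, the height gap is $2\lambda=\sqrt{2\pi}$.

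For a local set $\Ab$ of $\Phi$, we write $\Phi_\Ab$ for the associated conditional mean, which is harmonic off $\Ab$. All our local sets are connected and contain $\partial\Df$. We use the following facts from \cite{SS}. Subsequential limits of discrete stopping sets are local. If $\Ab$ is local and $\Fb$ is a local set determined by $\Phi$, then $\Ab\cup\Fb$ is local, also when both sets are given. Moreover, $\Fb\setminus\Ab$ is a local set of $\Phi-\Phi_\Ab$, with conditional mean $\Phi_{\Ab\cup\Fb}-\Phi_\Ab$. Finally, in each component of $\Df\setminus(\Ab\cup\Fb)$, the function $\Phi_{\Ab\cup\Fb}-\Phi_\Fb$ tends to $0$ at the boundary points which are not in $\Ab$.

We need the following known results. Convergence is in probability, and sets converge in the Hausdorff metric.
\begin{enumerate}[(S1)]
\item The soup and its clusters converge jointly to the critical Brownian loop soup and the closures of its clusters. These \emph{limit clusters} are disjoint compact subsets of $\Df$, finitely many exceed any given diameter, and a fixed point a.s.\ belongs to none but is surrounded by some. Each compact set lying strictly inside the outer boundary of a limit cluster is eventually surrounded by a circuit of the approximating cluster $\Cc$. The sign of $\Cc$ converges, and $N^{-2}\sum_{x\in\Cc}|\varphi(x)|$, where the sum is over vertices, has a positive limit.
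\item For $u>0$, the component of the boundary in $\{\varphi<u\}$ converges to the \emph{first passage set} $\Fb^u$. This is a local set of zero area, determined by $\Phi$ and increasing in $u$. One has $\Phi_{\Fb^u}=u-\nu_u$, where $\nu_u$ is a positive measure carried by $\Fb^u$. The components of $\Df\setminus\Fb^u$ are called its \emph{holes}.
\item Let $t\ge0$. Each hole of $\Fb^{t+2\lambda}$ is a Jordan domain with closure in $\Df$. Its boundary is the outer boundary of the limit of a component of $\{\varphi>t\}$, and each compact subset of the hole is eventually surrounded by a circuit of that component.
\item The components of $\{\varphi<2\lambda\}$ converge, and finitely many of their limits exceed any given diameter. If such a limit meets a positive limit cluster $\Cc$, the intersection lies in a Jordan curve which is the boundary of a component of $\mathbb C\setminus\Cc$. Distinct curves of this kind are disjoint.
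\end{enumerate}

Statement (S1) combines \cite{LTF,ShW,BCL,Lu19} and \cite[Theorems~1--3]{ALS3}, and (S2) comes from \cite{ALS1,ALS2}. The other two follow from the description of these sets by the nested CLE$_4$ of $\Phi$ \cite[Section~3]{ALS3}, which we recall. Its loops are disjoint Jordan curves, and across each of them the height changes by $\pm2\lambda$. A positive cluster is what remains of the closed domain bounded by a loop of type $0\to2\lambda$ after removing the interiors of the next loops of type $2\lambda\to0$. The set $\Fb^{2\lambda}$ and the negative clusters of $\Phi-2\lambda$ in its holes are described in the same way, with the two types exchanged.

This gives (S4), and (S3) for $t=0$. For $t>0$, one applies the case $t=0$ in the holes of $\Fb^t$. The convergence theorems can be applied in holes because they allow for converging sequences of domains. No macroscopic cluster survives in a part of the domain that collapses in the limit, since by Lemma~\ref{l:small} it would contain a macroscopic loop.

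\section{Preliminary results}\label{s:prelim}

\subsection{Classical tools}\label{ss:classical}
The following finite-size criterion is taken from \cite[Section~6.2]{GNQ}.

\begin{lemma}\label{l:fs}
There are universal constants $\eps_0,c,C>0$ with the following property. Suppose that $L\ge8$ and $\Pb(\Ec_L(a))<\eps_0$. If $V\supset x+B_{2R}$, then an open path of $\varphi_V$ joins $x+B_L$ to $x+\partial B_R$ with probability at most $Ce^{-cR/L}$. Moreover, $\Pb(\Ec_N(a)\cup\Ec'_N(a))\le Ce^{-cN/L}$.
\end{lemma}

\begin{proof}
Call $y\in\lfloor L/4\rfloor\Zb^2$ active if the translate of $\Ec_L(a)$ by $y$ occurs for $X_{y+B_L}$. This process is finitely dependent, and for small $\eps_0$ it is dominated by a very subcritical Bernoulli process \cite{LSS}. A long open path of $\varphi_V$ produces a long path of active points. The last claim follows by a union bound.
\end{proof}

Since $\Pb(\Ec_L(a))$ is continuous in $a$, it follows that $L(a)<\infty$ if and only if $a<a_c$. In particular, $\Pb(\Ec_N(a_c))\ge\eps_0$ for all powers of two $N\ge8$.

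\begin{lemma}\label{l:cm}
Let $V$ be a disc or a box of radius $r\ge1$, centered at $0$.
\begin{enumerate}[(a)]
\item Let $h$ be harmonic in $V$, with $|h|\le M$ on $\frac34V$, and let $E$ depend only on the field in $\frac12V$. Each of $\Pb(\varphi_V+h\in E)$ and $\Pb(\varphi_V\in E)$ is at most $e^{CM^2}$ times the square root of the other.
\item Let $s>0$. The probability that $\frac12V$ contains a nearest-neighbor path of diameter at least $sr$ whose vertices satisfy $t+\varphi_V\le a_+$ tends to $0$ as $t\to\infty$, uniformly in $r$.
\item For large $r$, the field $\varphi_V$ has a closed circuit in $A(r/4,r/2)$ with probability at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product of $h$ and a smooth cutoff has Dirichlet energy at most $CM^2$. So (a) follows from the Cameron--Martin formula and the Cauchy--Schwarz inequality. For (b), cover $\frac12V$ by a bounded number of discs of radius much smaller than $sr$. When $t$ is large, with high probability each of them is surrounded by a small circuit traced by one of the excursions associated with $t-a_++\varphi_V$. On such a circuit, $t+\varphi_V>a_+$. (For bounded $r$, the claim is trivial.) Finally, (c) follows from (b), planar duality and (a).
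\end{proof}

By the FKG inequality for the soup, the circuits in (c) can be glued together. Thus the loops contained in the dilate of a fixed open set produce, with probability bounded below, a closed connected set that follows any prescribed curve in it.

\subsection{Independence across scales}
The next lemma is a lattice version of a standard argument for the continuum GFF, see \cite{MQ}. The assumption about open paths takes care of the drift of the local average.

\begin{lemma}\label{l:dec}
For all $K\ge10$ and $\eta>0$, there exists $\delta>0$ with the following property. Let $Q_1\subset\dots\subset Q_m$ be dyadic squares of consecutive sizes $r_j$, with corners $x_j$. Let $V_j=D(x_j,4Kr_j)$, and let $V\supset V_m$ be finite. Let $t\in[0,a_+]$, and for each $j$ let $E_j$ be a possibly empty event such that:
\begin{itemize}
\item $E_j$ depends only on the field in $A(x_j;2r_j,2Kr_j)$, and implies that this annulus contains an open path of diameter at least $r_j$;
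\item $\Pb(t+\varphi_{V_j}\in E_j)\le\delta$.
\end{itemize}
Then $\varphi_V$ belongs to at least $\eta m$ of the events $E_j$ with probability at most $2\cdot8^{-m}$.
\end{lemma}

\begin{proof}
Let $H_j$ be the harmonic extension to $V_j$ of the values of $\varphi_V$ outside $V_j$. By the Markov property, $H_j=\sum_{i\ge j}h_i$, where the $h_i$ are independent and $h_i$ is harmonic in $V_i$. Let $Z_i$ be the oscillation of $h_i$ on $\frac34V_i$. It is bounded by a constant times the average of $|h_i-h_i(x_i)|$ over $\frac78V_i$, and these Gaussian differences have bounded variances. Hence $\Eb[e^{Z_i}]\le C$.

By the gradient estimate for harmonic functions, the oscillation $Y_j$ of $H_j$ on $\frac34V_j$ is at most $C\sum_{i\ge j}2^{j-i}Z_i$. So $\sum_jY_j\le C'm$ with probability at least $1-8^{-m}$. In that case, at most $\eta m/2$ indices satisfy $Y_j>M:=2C'/\eta$.

Let $E'_j=\{\varphi_V\in E_j,\ Y_j\le M\}$. Its conditional probability given the field outside $V_j$ is at most some $\delta'$, which tends to $0$ with $\delta$. Indeed, we use Lemma~\ref{l:cm}(b) and symmetry if $|H_j(x_j)|$ exceeds a large constant, and Lemma~\ref{l:cm}(a) otherwise. Also, $E'_j$ is determined by the field outside $V_{j-s}$, for some $s=s(K)$. Therefore, at least $\eta m/2$ of the $E'_j$ occur with probability at most $2^m(\delta')^{\eta m/(2s)}$. This is at most $8^{-m}$ for small $\delta$.
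\end{proof}

\subsection{Further results on clusters}

\begin{lemma}\label{l:small}
Let $\Df$ be as in Section~\ref{ss:limits} and $s>0$. Consider the soup in the dilate of $\Df$ by $N$.
\begin{enumerate}[(a)]
\item The probability that the loops of diameter at most $\sigma N$ form, by themselves, a cluster of diameter at least $sN$ tends to $0$ as $N\to\infty$ and then $\sigma\to0$.
\item For large $N$, all clusters have diameter less than $sN$ with probability at least $c(s,\Df)>0$. The expected number of clusters of diameter at least $sN$ is at most $1/c(s,\Df)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails, and pass to the limit along a sequence with $N\to\infty$ and $\sigma\to0$. With positive probability, we obtain a continuum which is independent of the limiting Brownian soup and, by (S1), contained in one of its limit clusters. This is impossible, since a fixed point lies in no limit cluster.

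The first claim of (b) follows, because with positive probability, independently of the small loops, no loop has diameter greater than $\sigma N$. For the second one, reveal the clusters one at a time. Whenever a large one is found, the remaining loops form a soup in a smaller domain. So the number of large clusters is dominated by a geometric variable.
\end{proof}

\begin{lemma}[Mass of crossing clusters]\label{l:mass}
For every $\delta>0$, there exists $m_0>0$ such that for large $r$, the field $\varphi=\varphi_{D(40r)}$ has the following property with probability at least $1-\delta$. Every component $\Cc$ of $\{\varphi\ne0\}\cap A(4r,7r)$ that crosses $A(5r,6r)$ satisfies
\[
\sum_{y\in\Cc\cap A(5r,6r)\cap\Zb^2}|\varphi(y)|\ge m_0r^2 .
\]
\end{lemma}

\begin{proof}
Call a loop big if its diameter exceeds $\sigma r$. By Lemma~\ref{l:small}(a), for small $\sigma$ and outside an event of probability $\delta/3$, every such component meets a big loop in the middle third of $A(5r,6r)$. The big loops converge, so outside another event of probability $\delta/3$, they can be cut into at most $m=m(\sigma,\delta)$ arcs with diameters in $[\sigma r/20,\sigma r/5]$. Every crossing component then contains one of these arcs, lying in $A(5.2r,5.8r)$.

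On each arc of this kind, center $n$ disjoint discs of radius $s=\sigma r/(100n)$. Given the big loops, the soups in these $n$ discs are independent. By (S1), each of them has probability at least $1/2$ of containing a cluster which surrounds the center, and on which the square root of the occupation field sums to at least $cs^2$. Such a cluster meets the arc, so it is part of the same component. It remains to choose $n$ with $m2^{-n}\le\delta/3$.
\end{proof}

\section{Confinement of blocking paths}\label{s:conf}

In this section we prove Theorem~\ref{t:conf}. The parameters $K$ and $\delta$ are fixed, and defective means $(K,\delta)$-defective.

\subsection{Closed circuits made of small clusters}

Let $\Rc(\rho)$ be the event that all clusters of $\Lc_{D(100\rho)}$ have diameter at most $\rho/100$, and that $X_{D(100\rho)}$ has a closed circuit in $A(\rho,2\rho)$.

\begin{lemma}\label{l:ring}
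There exist $j_1\in\mathbb N$ and $c_1>0$ such that $\Pb(\Rc(2^{j_1}r))\ge c_1$ whenever $r$ is large enough and defective, uniformly in $a$.
\end{lemma}

\begin{proof}
Fix $j_1$ with $2^{j_1}\ge10^5K$. It suffices to take a sequence $r_n\to\infty$ of scales that are defective for levels $a_n$, and to bound the probability from below along a subsequence. We measure lengths in units of $r_n$.

\textbf{Step 1: one bead.} In $D(8K)$, reveal the clusters that meet the complement of $D(K)$. On the event in the definition of a defective scale, they avoid $D(5)$, and a closed path from $D(4)$ leaves the unexplored component of $D(5)$. By averaging and monotonicity, there is a deterministic lattice domain $\Omega^n$ with connected complement and $D(5)\subset\Omega^n\subset D(K)$ such that, with probability at least $\delta$, the field $X_{\Omega^n}$ has a closed path from $D(4)$ to within two lattice steps of the complement.

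Along a subsequence, $\Omega^n$ converges in the Carath\'eodory sense to a simply connected domain $\Omega\supset D(5)$. Let $f$ map the unit disc conformally onto $\Omega$. We choose $\frac12<s_1<\dots<s_5<1$ successively, and write $\Omega_i=f(D(s_i))$. First, take $s_1$ such that $\overline{D(4)}\subset\Omega_1$. Put
\[
Z_-=f\big(\{|z|\le s_1\}\cup\{\operatorname{Re}z\le-\tfrac12\}\big),\qquad
Z_+=f\big(\{|z|\ge s_2,\ \operatorname{Re}z\ge-\tfrac14\}\big).
\]
The limit clusters in the unit disc are locally finite and do not touch the circle. By conformal invariance, we can thus choose $s_2$ so that a cluster of the Brownian soup in $\Omega$ has a closure meeting both $Z_-$ and $Z_+$ with probability less than $\delta/8$.

Take any $s_3$, and stop the closed path when it leaves $\Omega_3$. Up to a further extraction, and to replacing $f(z)$ by $f(-z)$, it ends next to the arc $I=f(\{|z|=s_3,\operatorname{Re}z\ge0\})$ with probability at least $\delta/2$. By convergence of the loop measures, we can choose $s_4$ so that, for large $n$, a loop of $\Lc_{\Omega^n}$ meets $\Omega_3$ and leaves $\Omega_4$ with probability less than $\delta/8$. Take any $s_5$.

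We call $\Omega_5$ the \emph{bead}. By (S1) and monotonicity, the soup in any metric subgraph that lies between $\Omega_4$ and $\Omega_5$ has, for large $n$, probability at least $\delta/8$ of satisfying:
\begin{equation}\label{e:bead}
\text{a closed path joins $D(4)$ to $I$, and no cluster meets both $Z_-$ and $Z_+$.}
\end{equation}

\textbf{Step 2: a necklace.} Place translates of the bead along the circle of radius $\frac32\cdot2^{j_1}$, with consecutive centers at distance between $10K$ and $20K$. Join them by closed Jordan domains $T_i$, the \emph{tubes}, which are disjoint and have diameter at most $100K$. We choose $T_i$ so that it meets only the beads $i$ and $i+1$. In bead $i$ it stays in the copy of $Z_+$ and contains a neighborhood of the copy of $I$. In bead $i+1$ it stays in the copy of $Z_-$ and contains a neighborhood of the copy of $\overline{D(4)}$. None of this depends on $n$.

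Let $\sigma<1$ be much smaller than the distances between tubes and than $d(\Omega_4,\partial\Omega_5)$. In the soup of $D(100\cdot2^{j_1})$, reveal the clusters that are not contained in a bead. By Lemma~\ref{l:small}(b), with probability bounded below they all have diameter less than $\sigma$. Given this, \eqref{e:bead} holds in all beads with probability bounded below. On the resulting event, every cluster has diameter at most $2K$, and no cluster meets two tubes.

Let $G$ be the event that, for each $i$, the loops contained in $T_i$ produce a closed connected set containing circuits around the copies of $I$ and $D(4)$ in $T_i$. By the remark after Lemma~\ref{l:cm}, $\Pb(G)$ is bounded below. Since $G$ is increasing, the FKG inequality and Strassen's theorem allow us to obtain the soup conditioned on $G$ from the unconditioned soup by adding loops contained in the tubes.

Do this starting from the event constructed above. Afterwards, each cluster still meets at most one tube, so it has diameter at most $104K\le2^{j_1}/100$. The closed paths in the beads connect the closed sets of consecutive tubes, which creates a closed circuit along the necklace. Hence $\Pb(\Rc(2^{j_1}r_n)\mid G)$ is bounded below.
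\end{proof}

\subsection{Inserting circuits on the boundary of a cluster}

Let $K_0\ge200$ be a universal constant, to be specified in Section~\ref{ss:proofconf}, and let $\psi=\varphi_{D(4K_0R)}$. Fix a point $z$ of the plane, a disc $\mathsf D\subset D(2K_0R)$, an integer $m$ and a scale $\rho<R$.

A cluster $\Cc$ of $\psi$ is \emph{large} if its diameter is at least $R/3$. A point is \emph{$s$-accessible} for $\Cc$ if it can be joined to $z$ by a planar curve that stays at distance at least $s$ from $\Cc$. We say that $\Cc$ is:
\begin{itemize}
\item \emph{exposed} if it is large and $\mathsf D$ contains $m$ points that are $10\rho$-accessible, at distance exactly $10\rho$ from $\Cc$, and at mutual distances at least $\sqrt{\rho R}$;
\item \emph{ringed at $y$} if $d(y,\mathsf D)\le10\rho$, there is a closed circuit in $A(y;\rho,2\rho)$, and $D(y,\rho/2)$ contains both a point of $\Cc$ and a $\rho/10$-accessible point.
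\end{itemize}

\begin{lemma}\label{l:insert}
Suppose that $\Pb(\Rc(\rho))\ge c_1$, that $\rho$ is large, and that $\rho/R$ is small enough in terms of $m$. Let $t\ge0$, and define closed vertices using the field $t+\psi$. Then the expected number of positive clusters of $\psi$ that are exposed and nowhere ringed is at most $C(c_1)/m$.
\end{lemma}

\begin{proof}
Condition on a positive cluster $\Cc$ and on the field in it. On $\Cc$ we have $|t+\psi|\ge|\psi|$, and outside $\Cc$ we can apply \eqref{e:dom}. Given $\Cc$, being ringed somewhere is increasing in the set of closed vertices. So it suffices to take $t=0$, and we may then forget the signs. Call a cluster \emph{bare} if it is exposed and nowhere ringed.

\textbf{Step 1: many locations are ready.} For an exposed cluster $\Cc$, select points $w_1,\dots,w_m$ as in the definition by a fixed rule. Let $x_i$ be a point of $\overline\Cc$ closest to $w_i$, and let $y_i$ be the midpoint of $[w_i,x_i]$. Thus $d(y_i,\Cc)=5\rho$. Say that $i$ is \emph{ready} if:
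\begin{enumerate}[(i)]
\item the loops outside $\Cc$ that are contained in $D(y_i,100\rho)$ form clusters of diameter at most $\rho/100$, and produce a closed circuit in $A(y_i;\rho,2\rho)$;
\item no loop outside $\Cc$ crosses $A(y_i;50\rho,100\rho)$.
\end{enumerate}
Given $\Cc$, these two events are independent. The first has probability at least $c_1$, since on the translate of $\Rc(\rho)$, the loops that visit the circuit are too small to meet $\Cc$. By the Beurling estimate, the loops that avoid $\Cc$ and cross $A(y_i;50\rho,s)$ have total mass at most $C(\rho/s)^{1/2}$, for $100\rho\le s\le R$. So (ii) has probability at least $c$.

The same estimate shows that the loops which are relevant for two different indices have mass at most $C(\rho/R)^{1/4}$. Hence the covariance between the corresponding indicators of readiness is at most $1/m$. By Chebyshev's inequality, with conditional probability at least $1-C/m$, at least $cm$ indices are ready.

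\textbf{Step 2: adding one loop.} Let $\Lambda_i$ be the set of loops that stay within distance $\rho/100$ of the segment $[y_i,x_i]$, meet $D(y_i,\rho/100)$ and surround $x_i$. It has mass at least $c$. Suppose that $i$ is ready, and add a loop $\gamma\in\Lambda_i$ to the soup. This loop meets $\Cc$, and all other clusters that it meets have diameter at most $\rho/100$. The new cluster $\Cc'\supset\Cc$ thus differs from $\Cc$ only within distance $\rho/50$ of $[y_i,x_i]$.

We claim that $\Cc'$ is ringed at $y_i$. The circuit is still closed, and $\Cc'$ meets $D(y_i,\rho/2)$. The curve from $z$ to $w_i$ stays at distance $10\rho$ from $x_i$, hence at distance $5\rho$ from the segment. Extending it along $[w_i,y_i]$, we see that the point of that segment at distance $\rho/4$ from $y_i$ is $\rho/10$-accessible for $\Cc'$.

\textbf{Step 3: counting.} Call a loop $\gamma$ of the soup \emph{marked} if, after its removal, it belongs to the set $\Lambda_i$ of a ready index $i$ of a bare cluster. This cluster and this index are then unique, and we write $y(\gamma)=y_i$.

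Let $\gamma\ne\gamma'$ be marked loops of the same cluster $\Cc'$. By Step~2, $\Cc'$ is ringed at $y(\gamma)$. Removing $\gamma'$ changes the cluster and the occupation field only in $D(y(\gamma'),6\rho)$, and can only improve accessibility. Since the resulting cluster is bare, we must have $|y(\gamma)-y(\gamma')|\le10\rho$. On the other hand, $\gamma'$ is the only loop of diameter greater than $\rho/100$ that meets $D(y(\gamma'),\rho)$. Hence $|y(\gamma)-y(\gamma')|\ge\rho/2$.

Each large cluster therefore contains a bounded number of marked loops, and by Lemma~\ref{l:small}(b), the expected number of marked loops is bounded. By Mecke's formula,
\[
\Eb\Big[\sum_{\Cc\text{ bare}}\#\{\text{ready indices of }\Cc\}\Big]\le C .
\]
So the expected number of bare clusters with at least $cm$ ready indices is at most $C/m$. By Step~1 and Lemma~\ref{l:small}(b), the same bound holds for the exposed clusters with fewer ready indices.
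\end{proof}

\subsection{Open paths do not follow level lines}

\begin{definition}
Let $Q$ be a dyadic square of side $R$, let $t\ge0$ and $\eps\in(0,1/2)$. A field belongs to $\Tc(Q,t,\eps)$ if there is a continuum $\Gamma\subset A(x_Q;4R,K_0R)$ of diameter at least $R$, each point of which is within distance $\eps R$ of three paths of diameter at least $R$: an open path, a path of the metric graph on which the field is greater than $t$, and one on which it is smaller than $t+2\lambda$.
\end{definition}

For large $R$, this event depends only on the field in $A(x_Q;2R,2K_0R)$, as one sees by shortening the paths.

\begin{proposition}\label{p:triple}
For every $\delta'>0$, there exist $j_2\in\mathbb N$ and $\eps>0$ with the following property. If $Q$ has a large enough side $R$, and $2^{-j_2}R$ is defective, then
\[
\Pb\big(t+\varphi_{D(x_Q,4K_0R)}\in\Tc(Q,t,\eps)\big)\le\delta'\qquad\text{for all }t\ge0 .
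\]
\end{proposition}

\begin{proof}
Take $x_Q=0$, rescale by $1/R$, and couple $\psi$ with its scaling limit. This coupling involves neither $t$ nor $a$. Let $P$ and $F$ be the unions of the limits, with diameter at least $1/2$, of components of $\{\psi>0\}$ and $\{\psi<2\lambda\}$, respectively. By (S4), $P\cap F$ lies in finitely many disjoint Jordan curves $\gamma_i$. Each $\gamma_i$ is the boundary of a component $U_i$ of the complement of a limit cluster $\Cc_i\subset P$.

We make four successive choices. Each of the stated properties holds with probability at least $1-\delta'/5$, for large $R$.

(1) Choose a finite deterministic family of pairs $(z,\mathsf D)$ so that, for every arc $\alpha\subset\gamma_i\cap D(K_0+1)$ of diameter at least $1/2$, some pair satisfies
\[
z\in U_i,\qquad\gamma_i\cap\mathsf D\ne\emptyset,\qquad\gamma_i\cap2\mathsf D\subset\alpha .
\]
This is possible because the $\gamma_i$ are finitely many Jordan curves.

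(2) Choose $m$ so large that, whenever Lemma~\ref{l:insert} applies, every positive cluster which is exposed for one of these pairs is ringed somewhere for that pair.

(3) Choose the rescaled value $\rho=2^{-j}$ small enough for Lemma~\ref{l:insert}, and much smaller than the radii of the discs $\mathsf D$. We also require that the cluster approximating $\Cc_i$ be exposed for each pair with $z\in U_i$ and $\gamma_i\cap\mathsf D\ne\emptyset$. This holds for small $\rho$: join $z$ inside $U_i$ to $m$ distinct points of $\gamma_i\cap\mathsf D$, and stop these curves when they first come within distance $10\rho$ of the approximating cluster. We set $j_2=j+j_1$, so that Lemma~\ref{l:ring} provides the hypothesis of Lemma~\ref{l:insert}.

(4) Choose $\eps<\rho/10$ so that if a continuum in $D(K_0)$ has diameter at least $1$, and lies within distance $2\eps$ of both $P$ and $F$, then its $\rho/10$-neighborhood contains an arc $\alpha$ as in (1). This is possible by compactness, since as $\eps\to0$ such continua accumulate on continua contained in $P\cap F$.

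For large $R$, outside a last event of probability $\delta'/5$, all the components involved are within Hausdorff distance $\eps$ of their limits. Suppose that all these properties hold, and that $\Tc(Q,t,\eps)$ occurs, with continuum $\Gamma$. Take $\alpha\subset\gamma_i$ from (4) and $(z,\mathsf D)$ from (1). By (2) and (3), the cluster approximating $\Cc_i$ is ringed at some point $y$. The disc $D(y,0.6\rho)$ then meets both $U_i$ and $\Cc_i$, so it contains a point of $\gamma_i$. This point is in $2\mathsf D$, hence in $\alpha$. It follows that $\Gamma$ meets $D(y,0.7\rho)$, and that an open path of diameter at least $1$ meets $D(y,0.8\rho)$. This contradicts the presence of a closed circuit in $A(y;\rho,2\rho)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:conf}}\label{ss:proofconf}

Suppose that the theorem fails. Then, along a sequence $n\to\infty$, there are levels $a_n$ such that $2^{n+1}<L(a_n)$ and the set $\Delta_n=\{1\le k\le n:2^k\text{ is defective for }a_n\}$ has more than $\eta n$ elements.

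Let $k_n\le n$ maximize $|\Delta_n\cap[1,k]|-\eta k/2$. Then $k_n\ge\eta n/2$, and $|\Delta_n\cap(k_n-m,k_n]|\ge\eta m/2$ for all $m\le k_n$. After extraction, we obtain a set $\Delta\subset\mathbb N$ of lower density at least $\eta/2$ with the following property: writing $N=2^{k_n}$, for each $j\in\Delta$ the scale $2^{-j}N$ is defective for $a_n$ when $n$ is large.

Explore $\varphi_N$ from the boundary, revealing each vertex adjacent to $\Zb^2\setminus B_N$ or to an open vertex already revealed. Let $\Ab_N$ be the set of revealed vertices, together with the outer boundary of $B_N$. After rescaling and another extraction, $\Ab_N$ converges jointly with the field to a local set $\Ab$ of the GFF $\Phi$ in $\Df=(-1,1)^2$. We use the couplings of Section~\ref{ss:limits}. Only finitely many heights $t$ and $u$ will occur, so we may assume that all convergences are almost sure.

Since $2N<L(a_n)$, monotonicity in the domain gives
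\begin{equation}\label{e:nontrivial}
\Pb(\Ab_N\cap B_{N/2}\ne\emptyset)\ge\Pb(\Ec_{2N}(a_n))\ge\eps_0 .
\end{equation}
A fixed point of $\Df$ is a.s.\ not in $\Ab$, because the soups in disjoint dyadic annuli around it produce closed circuits independently, with probability bounded below. Finally, open paths do not cross circuits on which $\varphi_N>a_+$. So by (S3),
\begin{equation}\label{e:start}
\Ab\subset\Fb^{a_++2\lambda}\quad\text{a.s.}
\end{equation}

\textbf{Step 1: contacts are rare around every point.} Let $\delta'$ be given by Lemma~\ref{l:dec} for the parameters $K_0$ and $\eta/8$. Let $j_2$ and $\eps$ be given by Proposition~\ref{p:triple}, and set $\Jc=\{j\ge1:j+j_2\in\Delta\}$. This set has lower density at least $\eta/2$.

Write $R_j=2^{-j}$. For $t\in[0,a_+]$, say that $x\in\Df$ has a \emph{$t$-contact at scale $j$} if $A(x;6R_j,(K_0-2)R_j)$ contains a continuum of diameter at least $R_j$ that lies within distance $\eps R_j/2$ of each of the following sets: $\Ab$, $\Fb^{t+2\lambda}$, and the limit of a component of $\{\varphi_N>t\}$ with diameter at least $2R_j$.

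If $4K_0R_j$ is small compared to $d(x,\partial\Df)$, such a contact implies that $\varphi_N\in\Tc(Q,t,\eps)$ for large $n$, where $Q$ is the dyadic square of side $R_jN$ containing $Nx$. Apply Lemma~\ref{l:dec} to these events for $j\in\Jc\cap[1,m]$, omitting boundedly many values of $j$ and using empty events for $j\notin\Jc$. Take a union bound over the $O(4^m)$ squares of side $R_m$ that meet a given compact subset of $\Df$, and let $n\to\infty$. By the Borel--Cantelli lemma, for each fixed $t$, a.s.
\[
\limsup_{m\to\infty}\frac1m\#\{j\in\Jc\cap[1,m]:x\text{ has a $t$-contact at scale }j\}\le\frac\eta8\qquad\text{for all }x\in\Df .
\]
In view of the density of $\Jc$ and of the reverse Fatou lemma, there can be no event $\Hc$ of positive probability, and no random point $x$ which belongs to $\Df$ on $\Hc$, such that
\begin{equation}\label{e:contra}
\liminf_{j\to\infty}\Pb(x\text{ has a $t$-contact at scale }j\mid\Hc)\ge\tfrac12 .
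\end{equation}

\textbf{Step 2: points sampled from harmonic measure.} Let $\Ab'\supset\partial\Df$ be a random continuum, and let $O$ be the component of a point $z$ in $\Df\setminus\Ab'$. It is simply connected. Run an independent Brownian motion $\beta$ from $z$ until it leaves $O$, at a point $x$. For large $j$, let $w_j$ be its first point at distance $20R_j$ from $\partial O$.

By the Beurling estimate, we can fix the universal constant $K_0$ so that $|x-w_j|<(K_0-102)R_j$ with conditional probability at least $3/4$, given everything except the part of $\beta$ after $w_j$. As $j\to\infty$, any event can be approximated by events that do not depend on this part. So for every $\Hc$ of positive probability,
\begin{equation}\label{e:near}
\liminf_{j\to\infty}\Pb\big(|x-w_j|<(K_0-102)R_j\mid\Hc\big)\ge\tfrac34 .
\end{equation}
Again by the Beurling estimate, there is a universal $C_0\ge1$ such that a subset of $\partial O$ with harmonic measure at least $1/2$ from $y$ comes within distance $C_0\,d(y,\partial O)$ of $y$. Put $\eps'=\eps/(2C_0)$. Let $O_j$ be the component of $w_j$ in
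\[
\{y\in O\cap D(w_j,200R_j):\ d(y,\partial O)>\eps'R_j\}.
\]
Positive harmonic functions in $O$ satisfy a Harnack inequality on $\overline{O_j}$, with a constant that depends only on $\eps$.

The outer boundary of $O_j$ is connected and surrounds $D(w_j,19R_j)$. It also meets $D(w_j,20R_j)$, since the complement of $O$ is connected. Hence it contains a continuum $\Gamma_j\subset\overline{D(w_j,100R_j)}$ of diameter at least $20R_j$. All points of $\Gamma_j$ are at distance $\eps'R_j$ from $\partial O$. On the event in \eqref{e:near}, $\Gamma_j$ has a subcontinuum of diameter at least $R_j$ inside $A(x;6R_j,(K_0-2)R_j)$.

Now let $Z\subset\partial O$ be a closed set that does not depend on $\beta$. On $\{x\in Z\}$, the harmonic measure of $\partial O\setminus Z$ from $w_j$ tends to $0$, by L\'evy's zero--one law. By the Harnack inequality and the choice of $\eps'$,
\begin{equation}\label{e:density}
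\text{a.s.\ on $\{x\in Z\}$, the set $\Gamma_j$ lies within distance $\eps R_j/2$ of $Z$ for all large $j$.}
\end{equation}

\textbf{Step 3: lowering the level.} We claim that there exists $c_2=c_2(\eps)>0$ such that
\begin{equation}\label{e:descent}
\text{if $2\lambda\le v<u\le a_++2\lambda$, $u-v\le c_2$ and $\Ab\subset\Fb^u$ a.s., then $\Ab\subset\Fb^v$ a.s.}
\end{equation}
Let $\Ab'=\Ab\cup\Fb^v$. This is a local set contained in $\Fb^u$. Let $\Fc$ be generated by $\Ab$, $\Fb^v$, $\Phi_{\Fb^v}$ and $\Phi_{\Ab'}$. By (S2),
\[
u-\Phi_{\Ab'}=\Eb[\nu_u\mid\Fc]
\]
is a positive measure. Off $\Ab'$, it has a harmonic density $g\ge0$. The conditional expectation of this measure given $(\Fb^v,\Phi_{\Fb^v})$ has density $u-v$ off $\Fb^v$. Hence, for almost every $z$, we have $z\notin\Ab'$ a.s.\ and $\Eb[g(z)]\le u-v$.

Suppose that $\Ab\not\subset\Fb^v$ with positive probability. We can then choose such a point $z$ so that, with positive probability, $\Ab$ meets the hole of $\Fb^v$ containing $z$. Apply Step~2 to $\Ab'$ and $z$. Since $\Ab$ is connected, $\Pb(x\in\Ab)>0$. By (S3), $x\in\Df$.

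Along $\beta$, the function $g$ is a nonnegative local martingale. So it has a limit $g^*$, and $\Eb[g^*]\le u-v$. On $\{x\notin\Ab\}$, the boundary behavior recalled in Section~\ref{ss:limits} gives $g^*=u-v$. Therefore
\[
\Hc=\{x\in\Ab,\ g^*\le u-v\}
\]
has positive probability. This event is determined by $\Fc$ and $\beta$.

Next we show that
\begin{equation}\label{e:enter}
\Pb(\Fb^u\cap\overline{O_j}\ne\emptyset\mid\Fc,\beta)\le C(\eps)\,g(w_j)^{2/3}.
\end{equation}
Work conditionally on $\Fc$ and $\beta$. Let $\phi$ be a fixed smooth radial probability density, rescaled to $D(w_j,R_j)$, and set
\[
Y=(\Phi_{\Fb^u}-\Phi_{\Ab'},\phi)=g(w_j)-\nu_u(\phi).
\]
Since $\nu_u(\phi)\ge0$ has mean $g(w_j)$, we have $\Eb|Y|\le2g(w_j)$. Also, $Y$ is a conditional expectation of $(\Phi-\Phi_{\Ab'},\phi)$, a Gaussian variable whose variance is bounded by Koebe's theorem. Thus $\Eb[Y^4]\le C$. By the local set property and H\"older's inequality,
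\[
\Eb\big[(G_O-G_{O\setminus\Fb^u})(\phi,\phi)\big]=\Eb[Y^2]\le Cg(w_j)^{2/3},
\]
where $G$ denotes the Green's function.

If $\Fb^u$ meets $\overline{O_j}$, then a Brownian motion started in $D(w_j,R_j)$ has probability at least $c(\eps)$ of hitting $\Fb^u$ before leaving the $\eps'R_j/2$-neighborhood of $O_j$. Indeed, it only has to make a small loop around a point of $\Fb^u\cap\overline{O_j}$. On that neighborhood, $G_O\phi\ge c(\eps)$. So $(G_O-G_{O\setminus\Fb^u})(\phi,\phi)\ge c(\eps)$ in this case, which proves \eqref{e:enter}.

Choose $c_2$ so that $C(\eps)c_2^{2/3}\le1/4$ in \eqref{e:enter}. When $\Fb^u$ misses $\overline{O_j}$, this set lies in a hole $O'\subset O$ of $\Fb^u$. Every point of $\Gamma_j$ is then within distance $\eps'R_j$ of $\partial O'$. By (S3), $\partial O'$ is contained both in $\Fb^u$ and in the limit of a component of $\{\varphi_N>u-2\lambda\}$, and its diameter is at least $20R_j$. Combine this with \eqref{e:near}, \eqref{e:enter}, and \eqref{e:density} for $Z=\Ab\cap\partial O$. We obtain \eqref{e:contra} with $t=u-2\lambda$, which is impossible. This proves \eqref{e:descent}.

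Starting from \eqref{e:start} and using \eqref{e:descent} finitely many times, we conclude that
\begin{equation}\label{e:bottom}
\Ab\subset\Fb^{2\lambda}\quad\text{a.s.}
\end{equation}

\textbf{Step 4: using the signs.} Return to the lattice. Let $H$ be the hitting distribution of $\Ab_N$ by a random walk started at $0$, and let $h=\sum_yH(y)\varphi_N(y)$. By the strong Markov property of the field and \eqref{e:nontrivial},
\begin{equation}\label{e:var}
\Eb[h^2]=\Eb\Big[\sum_yH(y)G_{B_N}(y,0)\Big]\ge c .
\end{equation}
Here we used that, when $\Ab_N$ meets $B_{N/2}$, the walk hits it inside $B_{3N/4}$ with probability bounded below.

We also need to control the overshoot. Condition on $\Ab_N$, on which of its vertices are open, and on the values at the open ones. The remaining field is a GFF conditioned to have absolute value greater than $a_n$ at the closed vertices of $\Ab_N$. Let $M$ be the largest conditional $L^4$ norm at such a vertex $y$.

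Given all other values, $\varphi_N(y)$ is the average over its four neighbors, plus a standard Gaussian conditioned on an event of probability at least $c$. At one of these neighbors, the field is bounded by $a_+$. At each of the others, it is a convex combination of values on $\Ab_N$, plus a Gaussian of variance at most $4$. Hence $M\le\frac34M+C$, so $M\le C$. It follows that $\Eb[\sum_yH(y)\varphi_N(y)^4]\le C$.

The measure $H$ is determined by the soup, and given the soup, the signs of the clusters are independent. By the Cauchy--Schwarz inequality, applied twice,
\[
\Eb[h^2]=\Eb\Big[\sum_\Cc\Big(\sum_{y\in\Cc}H(y)|\varphi_N(y)|\Big)^2\Big]
\le\Eb\Big[\max_\Cc H(\Cc)\sum_yH(y)\varphi_N(y)^2\Big]
\le C\,\Eb\Big[\max_\Cc H(\Cc)^2\Big]^{1/2}.
\]
By \eqref{e:var} and symmetry, with probability at least $c$ some positive cluster satisfies $H(\Cc)\ge c$. By the Beurling estimate, its diameter is at least $c\,d(0,\Ab_N)-1$.

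Let $O$ be the component of $0$ in $\Df\setminus\Ab$. Since the sets $\Ab_N$ are connected, $H$ converges weakly to the harmonic measure of $O$ from $0$. By (S1), with positive probability there is thus a positive limit cluster $\Cc$ such that $Z=\Cc\cap\partial O$ has positive harmonic measure.

Apply Step~2 with $\Ab'=\Ab$, $z=0$ and $\Hc=\{x\in Z\}$. The set $Z$ is contained in $\Df$, in $\Cc$, in $\Ab$, and by \eqref{e:bottom} in $\Fb^{2\lambda}$. So \eqref{e:near} and \eqref{e:density} imply \eqref{e:contra} with $t=0$. This contradiction completes the proof of Theorem~\ref{t:conf}. \qed

\section{Upper bound on pivotal vertices}\label{s:piv}

We treat the two crossing events together, and we may assume that $N$ is large. Let $X=X_{B_N}$. Let $U$ be the set of occupation fields that have no open crossing. This set is increasing, and it is open because closed vertices are defined by a strict inequality.

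Fix $\eta\in(0,1)$. Take the constant $\delta$ of Lemma~\ref{l:dec} for the parameters $10$ and $\eta$. For this $\delta$, choose $m_0$ and $k_0\ge5$ so that Lemma~\ref{l:mass} holds for $r\ge2^{k_0}$. Let $\kappa\ge5$ be an integer, to be chosen in terms of $\eta$ and $m_0$ only, and put $K=2^{\kappa+2}$. Let $n$ be the largest integer with $100K2^n\le N$.

\subsection{Influence of a random walk}

For a dyadic square $Q$, set
\[
Q^+=D(x_Q,2r_Q),\qquad\Sigma_Q=A(x_Q;5r_Q,6r_Q).
\]
If $Q\subset Q'$, then $Q^+\subset Q'^+$. For $k_0\le k\le n$, let $\Qc_k$ be the set of dyadic squares $Q$ of side $2^k$ such that $Q^+$ meets $B_{N/2}$. Let $\Qc_{n+1}$ consist of a single root $\star$, with $\star^+=B_N$ and $r_\star=2^{n+1}$, which we regard as containing every square.

Let $T=\inf\{s:X+\ell_s\in U\}$ be the time at which an independent walk destroys the last open crossing. If $X\notin U$, then $X+\ell_s\notin U$ exactly when $s\le T$. The \emph{influence} of $Q$ is the following function of $X$:
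\[
I(Q)=r_Q^{-2}\sum_{y\in Q^+}\ind_{X\notin U}\,P_y(T<\zeta_{Q^+}).
\]
Each square has at most four times the influence of its parent. If $Q\ne\star$ and $I(Q)>0$, then there is an open crossing, but none once $Q^+$ is closed. By planar duality,
\begin{equation}\label{e:arms}
I(Q)>0\ \Longrightarrow\ \text{both an open path and a closed path cross }A(x_Q;3r_Q,N/10).
\end{equation}

The next lemma is the mechanism that compares different scales.

\begin{lemma}\label{l:concat}
Let $k+5\le k'\le n+1$, $Q'\in\Qc_{k'}$ and $V=Q'^+$. For $Q\in\Qc_k$ with $Q\subset Q'$, define
\[
M(Q,Q')=\sum_{z\in V}\sum_{y\in\Sigma_Q}|\varphi_V(z)\varphi_V(y)|\,\ind\{z\leftrightarrow y\text{ in }\Lc_V\}.
\]
There is a universal constant $C$ such that, for every function $Z\ge0$ of $\Lc_{B_N}\setminus\Lc_V$,
\[
\Eb\Big[Z\sum_{Q\in\Qc_k,\,Q\subset Q'}I(Q)M(Q,Q')\Big]\le C\,4^{k+k'}\,\Eb[Z\,I(Q')].
\]
\end{lemma}

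\begin{proof}
Let $r=2^k$, and note that $D(x_Q,7r)\subset V$. For $y\in\Sigma_Q$, define
\[
G_{Q,y}(X)=\ind_{X\notin U}\,P_y\big(T<\infty,\ S[0,T]\subset D(x_Q,7r),\ S[r^2,T]\subset Q^+\big),
\]
where the last condition is empty if $T<r^2$. For each $y'\in Q^+$, the walk from $y$ stays in $D(x_Q,7r)$ up to time $r^2$ and is then at $y'$ with probability at least $cr^{-2}$. Since $U$ is increasing, this initial piece can only help the rest of the walk to destroy the crossings. Therefore
\[
G_{Q,y}(X)\ge c\,I(Q).
\]

Condition on $\Lc_{B_N}\setminus\Lc_V$, so that $X$ is the sum of $X_V$ and of a fixed field. By \eqref{e:dynkin} and the Markov property of $S$, for $z\in V$,
\[
\sum_{y\in\Sigma_Q}\Eb\big[|\varphi_V(z)\varphi_V(y)|\,\ind_{z\leftrightarrow y}\,G_{Q,y}(X)\big]=\Eb\otimes E_z\big[\ind_{X\notin U,\,T<\infty}\,|\Theta_Q|\big],
\]
where $|\Theta_Q|$ is the Lebesgue measure of
\[
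\Theta_Q=\big\{s\le T:\ s<\zeta_V,\ S_s\in\Sigma_Q,\ S[s,T]\subset D(x_Q,7r),\ S[s+r^2,T]\subset Q^+\big\}.
\]
If $s<s'$ both belong to $\Theta_Q$, then $S_{s'}\notin Q^+$, so $s'<s+r^2$. Thus $|\Theta_Q|\le r^2$. Moreover, if $\Theta_Q$ is not empty, then $T<\zeta_V$ and $S_T\in D(x_Q,7r)$. The last condition holds for a bounded number of squares $Q$. Hence
\[
\sum_Q|\Theta_Q|\le C\,4^k\,\ind_{T<\zeta_V}.
\]
We conclude by summing over $z\in V$, multiplying by $Z$ and taking expectations.
\end{proof}

\subsection{Main estimate: a weighted recursion}

For a square $Q\ne\star$ of side $r$, consider the following two properties of $\varphi_N$.
\begin{enumerate}[(G1)]
\item The conclusion of Lemma~\ref{l:mass} holds at scale $r$ around $x_Q$.
\item If a closed path crosses $A(x_Q;4r,2Kr)$, then a cluster crosses $A(x_Q;5r,Kr)$.
\end{enumerate}
Call $Q$ \emph{bad} if an open path crosses $\Sigma_Q$ and one of these properties fails. Otherwise, call it \emph{good}. Let $b(Q)$ be the number of bad ancestors of $Q$ of side at most $2^n$, with $b(\star)=0$, and set
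\[
W(Q)=32^{-b(Q)},\qquad J_k=\sum_{Q\in\Qc_k}\Eb[W(Q)I(Q)].
\]
The weight $W(Q)$ is determined by the occupation field outside $\widetilde{Q^+}$, hence by $\Lc_{B_N}\setminus\Lc_{Q^+}$.

\begin{proposition}\label{p:rec}
There is a universal constant $C_1$ such that, for $k_0\le k\le n-\kappa$,
\[
J_k\le\frac12J_{k+1}+\frac{C_1}{m_0^2}\sum_{k'=k+\kappa}^{n+1}J_{k'} .
\]
\end{proposition}

\begin{proof}
If $Q$ is bad and $Q'$ is its parent, then $W(Q)I(Q)\le\frac18W(Q')I(Q')$. Each parent has four children, so the bad squares contribute at most $J_{k+1}/2$.

Now let $Q\in\Qc_k$ be good, with $I(Q)>0$. Denote by $Q_j$ its ancestor in $\Qc_j$. By \eqref{e:arms}, all the annuli $\Sigma_{Q_j}$ with $j\le n$ are crossed by open paths. So the good ancestors of $Q$ satisfy (G1) and (G2). By \eqref{e:arms} and (G2), some cluster $\Cc$ crosses $A(x_Q;5r_Q,Kr_Q)$. By (G1),
\begin{equation}\label{e:m1}
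\sum_{y\in\Cc\cap\Sigma_Q}|\varphi_N(y)|\ge m_04^k .
\end{equation}

Let $k'\le n+1$ be the smallest index such that $Q_{k'}^+$ contains all vertices of $\Cc$, and write $Q'=Q_{k'}$. If $k'\le n$, then $Kr_Q\le4\cdot2^{k'}$. So $k'\ge k+\kappa$ in all cases.

By minimality, $\Cc$ has a vertex at distance at least $2^{k'}$ from the corner of $Q_{k'-1}$. This vertex is at distance at least $2^{k'}/4$ from the corner of every $Q_j$ with $j<k'$. Consequently, $\Cc$ crosses $\Sigma_{Q_j}$ for all $j\in[k,k'-5]$. Let $j$ be the largest index in this range for which $Q_j$ is good. Then
\[
\sum_{z\in\Cc}|\varphi_N(z)|\ge m_04^j\qquad\text{and}\qquad W(Q)\le32^{-(k'-5-j)}\,W(Q')\le4^{5+j-k'}\,W(Q').
\]

All the loops of $\Cc$ belong to $\Lc_V$, where $V=Q'^+$. So $\Cc$ is a cluster of $\Lc_V$, and $|\varphi_V|=|\varphi_N|$ on $\Cc$. Together with \eqref{e:m1}, this gives $M(Q,Q')\ge m_0^24^{k+j}$, and therefore
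\[
W(Q)I(Q)\le4^5\,m_0^{-2}\,4^{-k-k'}\,W(Q')\,I(Q)\,M(Q,Q').
\]
We sum this bound over $Q$ and over the possible values of $k'$, and apply Lemma~\ref{l:concat} with $Z=W(Q')$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:piv}}

Choose $\kappa$ so large that $C_1m_0^{-2}\sum_{i\ge\kappa}2^{-\eta i}\le1/2$. From now on, constants may depend on $\eta$. For $k>n-\kappa$, the set $\Qc_k$ has bounded size, so $J_k\le C$. Downward induction in Proposition~\ref{p:rec} then gives
\begin{equation}\label{e:J}
J_k\le C\,2^{\eta(n-k)}\qquad\text{for all }k\ge k_0 .
\end{equation}

If $L(a)\le N/(\log N)^2$, then Lemma~\ref{l:fs} gives $\Eb[\Piv_N(a)]\le CN^2e^{-c(\log N)^2}\le C$. So assume that $L(a)>N/(\log N)^2$. Let $\delta'$ be given by Lemma~\ref{l:dec} for the parameters $2K$ and $\eta$. Theorem~\ref{t:conf} applies to all but $O(\log\log N)$ of the scales $2^k$ with $k\le n$. Hence at most $2\eta n$ of them are $(K,\delta')$-defective.

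Let $Q\in\Qc_{k_0}$. We apply Lemma~\ref{l:dec} twice to its ancestors: once to the events that $\Sigma_{Q_j}$ has an open crossing and (G1) fails, and once to the same events with (G2), at the scales that are not defective. This gives
\[
\Pb(b(Q)>4\eta n)\le C\,8^{-n}.
\]
Influences are bounded, and $|\Qc_{k_0}|\le C4^n$. So by \eqref{e:J},
\[
\sum_{Q\in\Qc_{k_0}}\Eb[I(Q)]\le32^{4\eta n}J_{k_0}+C\,4^n8^{-n}\le CN^{21\eta}.
\]
A walk started at a vertex closes it before its first jump with probability at least $e^{-a_+^2/2}$. Hence $\Piv_N(a)\le C\sum_{Q\in\Qc_{k_0}}I(Q)$. As $\eta$ is arbitrary, the first bound of the theorem follows.

For the second bound, let $f_x$ be the conditional density of $|\varphi_N(x)|$ given the values at the other vertices. The derivative of the crossing probability equals
\[
\sum_x\Eb\big[f_x(a)\,\ind\{\text{the crossing exists if $x$ is open, and not if $x$ is closed}\}\big].
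\]
Given the other values, $\varphi_N(x)$ is Gaussian with variance $1$ and with mean $\mu_x$, the average over the neighbors of $x$. Thus $f_x(a)\le1$, and $f_x(a)$ is at most $C(1+|\mu_x|)$ times the conditional probability that $x$ is open. Since $\mu_x$ has variance $O(\log N)$, we have $\Pb(|\mu_x|>C\log N)\le N^{-2}$. The derivative is therefore at most $C\log N\cdot\Eb[\Piv_N(a)]+C$, which completes the proof. \qed

\section{Correlation length: proof of Theorem~\ref{t:main}}\label{s:final}

Recall that $0<a_c<\infty$, and take $a_-<a_c<a_+$. Let $a\in[a_-,a_c)$. By Lemma~\ref{l:fs}, there is a universal power of two $C_2$ such that $\Pb(\Ec_N(a))\le\eps_0/2$ for $N=C_2L(a)$. On the other hand, $\Pb(\Ec_N(a_c))\ge\eps_0$. By Theorem~\ref{t:piv}, $\eps_0/2\le C(\eta)N^\eta(a_c-a)$. Hence
\begin{equation}\label{e:L}
L(a)\ge c(\eta)\,(a_c-a)^{-1/\eta}\qquad\text{for every }\eta>0 .
\end{equation}
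It remains to compare $\xi$ and $\chi$ with $L$.

Let $\mathbf Q$ be the $\sigma$-finite law of the pinned GFF on $\Zb^2$ plus a constant distributed according to Lebesgue measure. It is invariant under translations and lattice symmetries, and its restriction to the event that $0$ is open is $2a\,\mathbf P_a$. The law of $|\varphi_N|$ satisfies the FKG lattice condition \cite{KR}, and this condition is preserved by conditioning on $|\varphi_N(0)|\le a$. So connection events are positively correlated under $\mathbf P_a$. Translating by $-x$ under $\mathbf Q$, we get
\[
\tau_a(x+y)\ge\mathbf P_a(\text{open paths join $0$ to $-x$ and to $y$})\ge\tau_a(x)\tau_a(y).
\]
By Fekete's lemma, $\xi(a)$ exists and $\tau_a((n,0))\le e^{-n/\xi(a)}$ for all $n$. By \eqref{e:dom}, the closed set under $\mathbf P_a$ dominates that of a GFF in any finite domain avoiding $0$. Lemma~\ref{l:fs} thus shows that $\tau_a$ decays exponentially for $a<a_c$, so that $\xi(a)$ and $\chi(a)$ are finite.

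Now let $a$ be close to $a_c$ and $N=L(a)/2$, so that $\Pb(\Ec_N(a))\ge\eps_0$. Under $\mathbf Q$, the field in $B_N$ is the sum of $\varphi_N$ and of an independent harmonic function. This function is bounded by a constant on $B_{3N/4}$ on a set of measure at least $1$. By Lemma~\ref{l:cm}(a),
\begin{equation}\label{e:Q}
\mathbf Q(E)\ge c\,\Pb(\varphi_N\in E)^2\qquad\text{for every event $E$ that depends only on }B_{N/2}.
\end{equation}

\textbf{Correlation length.} Apply \eqref{e:Q} to $\Ec_N(a)$, and take a union bound over the endpoints of the crossing. We find a point $w$ with $m:=|w|_\infty\ge N/4$ and $\tau_a(w)\ge cN^{-2}$. By symmetry, we may assume that $w=(m,w_2)$. Then
\[
e^{-2m/\xi(a)}\ge\tau_a((2m,0))\ge\tau_a((m,w_2))\,\tau_a((m,-w_2))\ge cN^{-4}.
\]
Hence $\xi(a)\ge cL(a)/\log L(a)$.

\textbf{Mean cluster size.} We use the theorem of Gao and Zhang \cite[Theorem~1.1]{GZ} at the fixed level $a_c$. It provides $\theta>0$ such that, with probability tending to $1$, every path in $B_{N/2}\cap\{|\varphi_N|\le a_c\}$ whose endpoints are at distance at least $N/4$ has at least $N^{1+\theta}$ vertices. So, with probability at least $\eps_0/2$, the box $B_{N/2}$ contains a self-avoiding path with $N^{1+\theta}$ vertices that is open at level $a$. Counting connected pairs and using \eqref{e:Q}, we obtain
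\[
2a\,|B_{N/2}|\,\chi(a)\ge cN^{2+2\theta}.
\]
Hence $\chi(a)\ge cL(a)^{2\theta}$.

Together with \eqref{e:L}, these two bounds prove Theorem~\ref{t:main}. \qed

\end{document}
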